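\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sign}{\mathrm{sign}}

\begin{document}

\title[Cotype preservation without type]{On the expansiveness of coarse maps and cotype preservation without type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B. M. Braga and G. Lancien proved that a coarse map $X\to Y$ which is expanding at rate $\alpha$ forces $q_X\leq q_Y/(1-\alpha)$, provided $Y$ has nontrivial type. We find the optimal inequality for arbitrary $Y$, in terms of the H\"older exponent of the map at small distances. For this, we prove the metric cotype inequality in every space of cotype $q$ with scaling parameter $N^{1/2+\eps}$; the exponent $1/2$ is best possible. Without continuity nothing is preserved: we construct a coarsely universal Banach space of cotype $2$. Finally, we show that $c_0$ does not uniformly embed into any space of cotype $2$. Hence coarse embeddability between Banach spaces does not imply uniform embeddability.
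\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much cotype a Banach space inherits from a space into which it can be mapped nonlinearly, when nothing is assumed about the type of the target. We first fix the terminology. Banach spaces are real and nonzero. For a map $f\colon (X,d)\to (Y,\partial)$ between metric spaces, put
\[\omega_f(t)=\sup_{d(x,z)\leq t}\partial(f(x),f(z))\quad\text{and}\quad \rho_f(t)=\inf_{d(x,z)\geq t}\partial(f(x),f(z)).\]
The map is \emph{coarse} if $\omega_f$ is finite, and a \emph{coarse embedding} if moreover $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if it is uniformly continuous and $\rho_f(t)>0$ for all $t>0$. B. M. Braga and G. Lancien weakened the condition on $\rho_f$ as follows.

\begin{definition}[{\cite[Definition 1.1]{BL}}]
Let $\alpha\in[0,1]$. A map $f\colon X\to Y$ between Banach spaces is \emph{expanding at rate $\alpha$} if to each $L>0$ there corresponds a function $\rho$, tending to infinity at infinity, such that $\|f(x)-f(z)\|\geq\rho(\|x-z\|)$ whenever $\|x-z\|\geq L\max\{\|x\|^\alpha,\|z\|^\alpha\}+L$.
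\end{definition}

Coarse embeddings are expanding at every rate. A Banach space $Y$ has \emph{cotype} $q\in[2,\infty)$ if there is $C$ such that
\[\Big(\sum_i\|y_i\|^q\Big)^{1/q}\leq C\Big(\E\Big\|\sum_i\eps_iy_i\Big\|^q\Big)^{1/q}\]
for all finite families in $Y$, the $\eps_i$ being independent random signs. We write $C_q(Y)$ for the least such $C$, and $q_Y\in[2,\infty]$ for the infimum of these $q$. Extending a theorem of M. Mendel and A. Naor (\cite[Theorem 1.11]{MN}), Braga and Lancien showed that if \emph{$Y$ has nontrivial type} and some coarse map $X\to Y$ is expanding at rate $\alpha$, then
\begin{equation}\label{EqBL}
q_X\leq \frac{q_Y}{1-\alpha}
\end{equation}
(\cite[Theorem 1.3]{BL}). The assumption on $Y$ cannot simply be deleted. Indeed, L. Cheng and C. Liu recently proved that, for $\theta\in(0,1)$, the Lipschitz-free space over any snowflake $(M,d^\theta)$ has cotype $q$ for all $q>2/(1-\theta)$ (\cite[Proposition 2.1]{CL}). So $c_0$ embeds coarsely and uniformly into spaces of every cotype $q>2$. Our results say what replaces \eqref{EqBL} for general targets, and what happens at $q=2$.

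\subsection{H\"older maps and cotype preservation}
We call $f$ \emph{$\theta$-H\"older at small distances} if $\omega_f(t)=O(t^\theta)$ as $t\to0$. Let $E_p=\ell_p$ for $p<\infty$ and $E_\infty=c_0$.

\begin{theorem}\label{ThmMain}
Let $\alpha\in[0,1)$ and $\theta\in(0,1]$.
\begin{enumerate}
\item\label{Main1} Let $X$ and $Y$ be any Banach spaces. If there is a coarse map $X\to Y$ which is $\theta$-H\"older at small distances and expanding at rate $\alpha$, then
\[\frac1{q_Y}\leq\frac{1-\theta}2+\frac{\theta}{(1-\alpha)q_X}.\]
\item\label{Main2} Conversely, if $p\in[2,\infty]$ and $q\in[2,\infty)$ satisfy $\frac1q<\frac{1-\theta}2+\frac\theta{(1-\alpha)p}$, then there is such a map from $E_p$ into a separable space of cotype $q$. If $\alpha=0$ or $p=\infty$, equality is allowed too.
\end{enumerate}
\end{theorem}

Thus the inequality is optimal in the whole range of the parameters. For $\theta=1$ it is \eqref{EqBL}, and that case is within reach of the estimates in \cite{MN}. For $q_Y=2$ it is \eqref{EqBL} however small $\theta$ is. Theorem \ref{ThmMain} trades the hypothesis on $Y$ in \cite{BL} for a continuity hypothesis on the map, which by Theorem \ref{ThmUniversal} below is unavoidable. The examples come from Mazur maps and the following result.

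\begin{theorem}\label{ThmSnow}
Let $p\in[2,\infty]$, $\theta\in(0,1)$ and $\frac1q=\frac{1-\theta}2+\frac\theta p$. There are a separable Banach space $Y$ with $C_q(Y)\leq\sqrt2$ and a map $g\colon E_p\to Y$ such that $\|g(x)-g(z)\|=\|x-z\|^\theta$ for all $x,z\in E_p$.
\end{theorem}

For $p=\infty$ this reaches, with a different space, the endpoint $q=2/(1-\theta)$ not covered in \cite{CL}. We also obtain a purely large scale statement.

\begin{corollary}\label{CorCompression}
Let $2\leq q<p\leq\infty$. Consider the $\beta\geq0$ for which some coarse map $f$ from $E_p$ into a space of cotype $q$ satisfies $\rho_f(t)\geq t^\beta$ for large $t$. Their supremum is $(\frac12-\frac1q)/(\frac12-\frac1p)$.
\end{corollary}

\subsection{The scaling parameter in metric cotype}
Following \cite{MN}, let $m_q(Y,N,\Gamma)$ be the least even $m$ such that every $F\colon\Z_m^N\to Y$ satisfies
\begin{equation}\label{EqMC}
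\sum_{j=1}^N\E_y\Big\|F\Big(y+\frac m2e_j\Big)-F(y)\Big\|^q\leq\Gamma^qm^q\,\E_{y,\eps}\|F(y+\eps)-F(y)\|^q,
\end{equation}
where $y\in\Z_m^N$ and $\eps\in\{-1,0,1\}^N$ are independent and uniform. Mendel and Naor proved that $m=O(N^{1/q})$ suffices if $Y$ has cotype $q$ and nontrivial type, and asked whether cotype $q$ is enough (\cite[Theorem 4.1 and Section 8]{MN}). For $q>2$, the examples of \cite{CL} show that it is not. For $q=2$, the answer is positive for $L_1$ (\cite{CWX}) and for the trace class (\cite{JLW}); see also \cite{EMN,Wan} for related work. The best bound we know of for general $Y$ is $O(N^{1+1/q})$, due to O. Giladi, M. Mendel and A. Naor, who also showed that their smoothing scheme cannot go below $N^{1/2+1/q}$ (\cite{GMN}). The correct exponent turns out to be $1/2$ for every $q$.

\begin{theorem}\label{ThmScale}
Let $q\in[2,\infty)$.
\begin{enumerate}
\item\label{Scale1} If $Y$ has cotype $q$ and $J\in\N$, then \eqref{EqMC} holds with $\Gamma=6(10\,C_q(Y))^J$ for all $N$ and all even $m\geq2N^{1/2+1/J}$.
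\item\label{Scale2} There is a space $Y$ of cotype $q$ such that, for every $\Gamma$, there is $c>0$ with $m_q(Y,N,\Gamma)\geq c\sqrt N$ for all $N$. If $q=2$, this holds with $c\sqrt N\log N$ in place of $c\sqrt N$.
\end{enumerate}
\end{theorem}

In particular, the question of Mendel and Naor has a negative answer for $q=2$ as well.

\subsection{Embeddings into spaces of cotype 2}
No Banach space has cotype better than $2$, so the next theorem shows that \eqref{EqBL} fails as badly as possible for general coarse maps. We write $\log_+t=\log\max\{1,t\}$.

\begin{theorem}\label{ThmUniversal}
For every metric space $(M,d)$ there are a Banach space $Y$ with $C_2(Y)\leq136$ and a map $f\colon M\to Y$ such that
\[1+\log_+d(x,z)\leq\|f(x)-f(z)\|\leq1+2\log_+d(x,z)\quad\text{for all }x\neq z.\]
In particular, there is a separable Banach space of cotype $2$ into which every separable metric space coarsely embeds.
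\end{theorem}

Neither the logarithm nor the discontinuity can be avoided.

\begin{theorem}\label{Thmc0}
Let $X$ and $Y$ be Banach spaces with $q_X=\infty$ and $Y$ of cotype $q$.
\begin{enumerate}
\item\label{c01} Every coarse map $f\colon X\to Y$ satisfies, as $t\to\infty$, $\rho_f(t)=O(t^{1-2/q})$ if $q>2$ and $\rho_f(t)=O(\log t)$ if $q=2$.
\item\label{c02} If $q=2$, the unit ball $B_X$ does not uniformly embed into $Y$, and no uniformly continuous map $X\to Y$ is expanding at any rate $\alpha\in[0,1]$.
\end{enumerate}
\end{theorem}

By Theorems \ref{ThmSnow} and \ref{ThmUniversal}, both bounds in \eqref{c01} are attained for $X=c_0$. N. Kalton asked whether coarse and uniform embeddability are equivalent for Banach spaces (see \cite{Ros,Nao}). Theorems \ref{ThmUniversal} and \ref{Thmc0} immediately give a negative answer.

\begin{corollary}
There is a separable Banach space into which $c_0$ embeds coarsely but not uniformly.
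\end{corollary}

\section{Snowflakes of $\ell_p$}

In this section we prove Theorem \ref{ThmSnow} and deduce Theorem \ref{ThmMain}\eqref{Main2}. Throughout the paper, $\gamma,\gamma_1,\gamma_2,\ldots$ are independent standard Gaussian variables, and $\mathcal M_0(S)$ is the space of finitely supported signed measures of total mass zero on a set $S$. We use Khintchine's inequality in the form $(\sum a_i^2)^{1/2}\leq\sqrt2\,\E|\sum\eps_ia_i|$ (\cite{Sza}). With Minkowski's inequality, it gives
\begin{equation}\label{EqL1}
\Big(\sum_i\|h_i\|_1^2\Big)^{1/2}\leq\sqrt2\,\E\Big\|\sum_i\eps_ih_i\Big\|_1
\end{equation}
in every $L_1$-space.

For a finitely supported sequence $a$, let $G(a)=\exp(\sum_ja_j\gamma_j-\frac12\|a\|_2^2)$. This is the density of the Gaussian measure shifted by $a$, so
\[\|G(a)-G(a')\|_1=\tau(\|a-a'\|_2),\quad\text{where }\tau(t)=2\,\mathbb P(|\gamma|\leq t/2).\]
Fix $\theta\in(0,1)$ and let $\kappa=\int_0^\infty\tau(t)t^{-1-\theta}dt<\infty$. A \emph{weight} is a finitely supported nonnegative sequence $w$; products of sequences are coordinatewise. For $\mu\in\mathcal M_0(E_p)$, put
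\[\|\mu\|_w=\frac1\kappa\int_0^\infty\Big\|\int G(twx)\,d\mu(x)\Big\|_1\frac{dt}{t^{1+\theta}}.\]

\begin{lemma}\label{LemWeights}
For all weights $w,w'$, all $\lambda\geq0$ and all $x,z\in E_p$,
\begin{enumerate}
\item $\|\delta_x-\delta_z\|_w=\|w(x-z)\|_2^\theta$ and $\|\cdot\|_{\lambda w}=\lambda^\theta\|\cdot\|_w$, and
\item $\|\cdot\|_{w'}\leq\|\cdot\|_w$ if $w'\leq w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is a change of variable in $t$. For the second, write $w'=cw$ with $0\leq c_j\leq1$, and let $(\gamma_j')_j$ be an independent copy of $(\gamma_j)_j$. The Mehler operator
\[H\mapsto\E_{\gamma'}H\big((c_j\gamma_j+(1-c_j^2)^{1/2}\gamma_j')_j\big)\]
is a contraction of $L_1$ and sends $G(a)$ to $G(ca)$. Apply it for each $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSnow}]
Define $s\in[2,\infty]$ by $\frac1s=\frac12-\frac1p$, so that $\frac1q+\frac\theta s=\frac12$. Put
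\[\|\mu\|=\sup\{\|\mu\|_w\mid w\text{ a weight},\ \|w\|_s\leq1\}.\]
By Lemma \ref{LemWeights} and the duality in H\"older's inequality, $\|\delta_x-\delta_z\|=\|x-z\|_p^\theta$. In particular, $\|\cdot\|$ is a finite seminorm on $\mathcal M_0(E_p)$. Let $Y$ be the completion of the associated normed space and $g(x)=\delta_x-\delta_0$. As $g$ is continuous, $Y$ is separable.

Take $\mu_1,\ldots,\mu_n\in\mathcal M_0(E_p)$ and weights $w_i$ with $\|w_i\|_s\leq1$. Let $a_i=\|\mu_i\|_{w_i}$. By homogeneity, it is enough to show that $\sqrt2\,\E\|\sum\eps_i\mu_i\|\geq1$ when $\sum a_i^q=1$. Let $\lambda_i=a_i^{q/s}$ (so $\lambda_i=1$ if $s=\infty$) and $w=\max_i\lambda_iw_i$. Then $\|w\|_s\leq1$, and Lemma \ref{LemWeights} gives
\[\|\mu_i\|_w\geq\lambda_i^\theta a_i=a_i^{q/2}.\]
Since $\|\mu\|_w$ is the $L_1$-norm of a linear function of $\mu$, \eqref{EqL1} yields
\[\sqrt2\,\E\Big\|\sum_i\eps_i\mu_i\Big\|\geq\Big(\sum_i\|\mu_i\|_w^2\Big)^{1/2}\geq1.\qedhere\]
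\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}\eqref{Main2}]
If $\frac1q\leq\frac{1-\theta}2+\frac\theta p$, use Theorem \ref{ThmSnow}, or the identity of $\ell_p$ if $\theta=1$. This covers the cases $\alpha=0$ and $p=\infty$. Otherwise, define $r$ by $\frac1q=\frac{1-\theta}2+\frac\theta r$. Then $2\leq r<p<\infty$ and $\alpha>\frac{p-r}p$. For such parameters, the homogeneous Mazur map $\ell_p\to\ell_r$ is Lipschitz and expanding at rate $\alpha$ (\cite[Theorem 1.2 and Lemma 2.2]{BL}). Compose it with the map which Theorem \ref{ThmSnow} gives for $\ell_r$, or with the identity if $\theta=1$.
\end{proof}

\section{Metric cotype and cotype preservation}

We now prove Theorem \ref{ThmScale}\eqref{Scale1} and derive Theorem \ref{ThmMain}\eqref{Main1} from it. As in \cite{MN,GMN}, we smooth $F$ and apply cotype to derivatives of the smoothed map. The difference is that cotype is applied $J$ times, to $N^{1/J}$ vectors each time, and that the smoothing errors are estimated by induction.

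\subsection{A symmetric seminorm}\label{SubsecSeminorm}
Fix $Y$ of cotype $q$, an even $m$, and $F\colon\Z_m^N\to Y$. Let $C=C_q(Y)\geq1$. As in \cite{CWX}, we extend $F$ to $\R^N$ by $F(x)=F(\lfloor x\rfloor)$. For $k\leq N$ we identify $\R^k$ with the first $k$ coordinates of $\R^N$. Given a finite signed Borel measure $\mu$ on $\R^N$, let
\[\|\mu\|_F=\Big(\E_{x,U}\Big\|\int F(x+Uv)\,d\mu(v)\Big\|^q\Big)^{1/q},\]
where $x$ is uniform in $[0,m)^N$ and $U$ is an independent uniform signed permutation matrix. This is the norm in $L_q(Y)$ of a linear function of $\mu$. So it is a seminorm which satisfies the cotype $q$ inequality with constant $C$. It is invariant under translations and signed permutations. Hence, by Minkowski's inequality, convolution with a probability measure does not increase it.

Put $D(v)=\|\delta_v-\delta_0\|_F$; this function is subadditive. For a random variable $\xi$ and a random vector $Z$, we denote by $\E(\xi\delta_Z)$ the measure $A\mapsto\E(\xi1_{Z\in A})$. Minkowski's inequality also gives
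\begin{equation}\label{EqMink}
\|\E(\xi\delta_Z)-\E(\xi\delta_{Z'})\|_F\leq\E\big(|\xi|D(Z-Z')\big)
\end{equation}
and, if $S$ is the law of $Z$,
\begin{equation}\label{EqSmooth}
D(u)\leq2\,\E D(Z)+\|(\delta_u-\delta_0)*S\|_F.
\end{equation}
Finally, let $\Delta=3(\E_{y,\eps}\|F(y+\eps)-F(y)\|^q)^{1/q}$. The left-hand side of \eqref{EqMC} equals $ND(\frac m2e_1)^q$.

\begin{lemma}\label{LemShort}
For all $v\in\R^N$, $D(v)\leq\lceil\|v\|_\infty\rceil\Delta$.
\end{lemma}

\begin{proof}
We may assume $\|v\|_\infty\leq1$. Let $u$ be uniform in $[0,1)^N$. For each $U$, the vectors $\lfloor u+Uv\rfloor$ and $U\lfloor u+v\rfloor$ have the same law, since both round the coordinates of $Uv$ independently and without bias. Hence $D(v)^q=\E_uD(\lfloor u+v\rfloor)^q$, and we may assume $v\in\{-1,0,1\}^N$.

Write $v=\xi^1+\xi^2+\xi^3$ at random, independently in each coordinate, as follows. If $v_j=0$, then $(\xi_j^1,\xi_j^2,\xi_j^3)$ is a random permutation of $(1,-1,0)$. Otherwise it is a random permutation of $(v_j,0,0)$ or of $(v_j,v_j,-v_j)$, each with probability $1/2$. Every $\xi_j^i$ vanishes with probability $1/3$. As $D$ is invariant under changes of sign, $\E D(\xi^i)^q=\E D(\eps)^q=(\Delta/3)^q$. Subadditivity concludes.
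\end{proof}

The next lemma is the only place where cotype is used. Given $n$, let $\bar\gamma=n^{-1/2}\sum_{i\leq n}\gamma_i$. Recall that the vector $(\gamma_i-n^{-1/2}\bar\gamma)_{i\leq n}$ is independent of $\bar\gamma$.

\begin{lemma}\label{LemSym}
Let $nk\leq N$, let $V\colon\R\to\R^k$ be an odd Borel map, and let $Z=(V(\gamma_1),\ldots,V(\gamma_n))\in\R^{nk}$. If $\lambda$ is a probability measure carried by vectors whose first $nk$ coordinates vanish, then
\[\|\E(\gamma_1\delta_Z)*\lambda\|_F\leq Cn^{1/2-1/q}\|\E(\bar\gamma\delta_Z)*\lambda\|_F.\]
\end{lemma}

\begin{proof}
Let $\mu_i=\E(\gamma_i\delta_Z)*\lambda$. Exchanging the first and the $i$-th block of $k$ coordinates sends $\mu_1$ to $\mu_i$. Changing the sign of the $i$-th block sends $\mu_i$ to $-\mu_i$ and fixes the other $\mu_j$. So $\|\mu_i\|_F=\|\mu_1\|_F$ and $\|\sum\eps_i\mu_i\|_F=\|\sum\mu_i\|_F$ for all signs. By cotype, $n^{1/q}\|\mu_1\|_F\leq C\|\sum\mu_i\|_F$, and $\sum\mu_i=n^{1/2}\E(\bar\gamma\delta_Z)*\lambda$.
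\end{proof}

\subsection{The scaling parameter}

\begin{proof}[Proof of Theorem \ref{ThmScale}\eqref{Scale1}]
Let $n=\lfloor N^{1/J}\rfloor$ and $b=Cn^{1/2-1/q}\geq1$. For $0\leq L\leq J$, put
\[\Phi_L=\sup\{D(u)\mid u\in\R^{n^{J-L}},\ \|u\|_\infty\leq n^{1+L/2}\}.\]
By subadditivity,
\begin{equation}\label{EqPhi}
D(u)\leq(1+n^{-1-L/2}\|u\|_\infty)\Phi_L\quad\text{for all }u\in\R^{n^{J-L}}.
\end{equation}
Lemma \ref{LemShort} gives $\Phi_0\leq n\Delta$. We claim that, for $1\leq L\leq J$,
\begin{equation}\label{EqRec}
\Phi_L\leq4(\Phi_0+\cdots+\Phi_{L-1})+2nb^L\Delta.
\end{equation}

Fix $u$ as in the definition of $\Phi_L$ and let $k=n^{J-L}$. Define $v_l\in\R^{kn^l}$, for $0\leq l\leq L$, by
\[v_0=u/n\quad\text{and}\quad v_{l+1}=n^{-1/2}(v_l,\ldots,v_l)\quad(n\text{ blocks}).\]
Thus $\|v_l\|_\infty\leq n^{(L-l)/2}$. Let $A_l=\E(\gamma\delta_{\gamma v_l})$ and, for $l<L$, let $\Lambda_l$ be the law of $(0,\gamma_2v_l,\ldots,\gamma_nv_l)\in\R^{kn^{l+1}}$.

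Apply Lemma \ref{LemSym} with $V(s)=sv_l$ and $\lambda=\Lambda_{l+1}*\cdots*\Lambda_{L-1}$, which is $\delta_0$ if $l=L-1$. On the left, $\E(\gamma_1\delta_Z)=A_l*\Lambda_l$. On the right, $Z$ is the sum of $\bar\gamma v_{l+1}$ and a vector independent of $\bar\gamma$, so $\E(\bar\gamma\delta_Z)$ is the convolution of $A_{l+1}$ with a probability measure. Therefore
\[\|A_l*\Lambda_l*\cdots*\Lambda_{L-1}\|_F\leq b\,\|A_{l+1}*\Lambda_{l+1}*\cdots*\Lambda_{L-1}\|_F.\]
Since $\|v_L\|_\infty\leq1$ and $\E\gamma=0$, \eqref{EqMink} and Lemma \ref{LemShort} give $\|A_L\|_F\leq\E|\gamma|(1+|\gamma|)\Delta\leq2\Delta$. Hence
\[\|A_0*\Lambda_0*\cdots*\Lambda_{L-1}\|_F\leq2b^L\Delta.\]

Let $P$ be the law of $\gamma v_0$ and $S=P*\Lambda_0*\cdots*\Lambda_{L-1}$. The Gaussian density $\varphi$ satisfies $\varphi(a-n)-\varphi(a)=\int_0^n(a-s)\varphi(a-s)\,ds$, which means that $(\delta_u-\delta_0)*P=\int_0^n\delta_{sv_0}*A_0\,ds$. It follows that
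\begin{equation}\label{EqMainTerm}
\|(\delta_u-\delta_0)*S\|_F\leq2nb^L\Delta.
\end{equation}
On the other hand, $S$ is the law of $Z_0+\cdots+Z_{L-1}$, where $Z_0$ has law $P*\Lambda_0$ and $Z_l$ has law $\Lambda_l$ for $l\geq1$. With $L'=L-l-1$, we have $Z_l\in\R^{n^{J-L'}}$ and
\[\E\|Z_l\|_\infty\leq\|v_l\|_\infty\,\E\max_{i\leq n}|\gamma_i|\leq n^{(L-l)/2}n^{1/2}=n^{1+L'/2}.\]
So $\E D(Z_l)\leq2\Phi_{L-l-1}$ by \eqref{EqPhi}. Together with \eqref{EqSmooth} and \eqref{EqMainTerm}, this proves \eqref{EqRec}.

By induction, \eqref{EqRec} gives $\Phi_L\leq2n(5b)^L\Delta$. Since $m/2\geq n^{1+J/2}$ and $n^J\geq2^{-J}N$, we get from \eqref{EqPhi} that
\[D\Big(\frac m2e_1\Big)\leq\frac{m\,\Phi_J}{n^{1+J/2}}\leq2m(5C)^Jn^{-J/q}\Delta\leq2m(10C)^JN^{-1/q}\Delta.\]
This is \eqref{EqMC} with $\Gamma=6(10C)^J$.
\end{proof}

\subsection{Cotype preservation}\label{SubsecTorus}
We use the tori of \cite[Lemma 7.1]{MN} and \cite[Lemma 3.2]{BL}. Let $X$ be infinite dimensional and $p=q_X$. By the Maurey--Pisier theorem (\cite{MP}), $X$ contains each $\ell_p^n$ with distortion arbitrarily close to $1$. So for each $N$ there is a real-linear map $T\colon\ell_p^N(\C)\to X$ with $\frac12\|z\|\leq\|Tz\|\leq\|z\|$. For $R>0$ and even $m$, define $h\colon\Z_m^N\to X$ by $h(y)=R\,T((e^{2\pi iy_j/m})_j)$. Then, for all $y\in\Z_m^N$, $j\leq N$ and $v\in\Z^N$,
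\begin{equation}\label{EqTorus}
\begin{gathered}
\|h(y)\|\leq RN^{1/p},\qquad\|h(y+\tfrac m2e_j)-h(y)\|\geq R,\\
\|h(y+v)-h(y)\|\leq2\pi RN^{1/p}\|v\|_\infty/m.
\end{gathered}
\end{equation}
Suppose $Y$ has cotype $q$ and $f\colon X\to Y$ is coarse. Fix $J$ and let $m$ be the least even integer not below $2N^{1/2+1/J}$. Theorem \ref{ThmScale}\eqref{Scale1}, applied to $f\circ h$, gives $x,z\in X$ of norm at most $RN^{1/p}$ such that $\|x-z\|\geq R$ and
\begin{equation}\label{EqKey}
\|f(x)-f(z)\|\leq4\Gamma N^{\frac12+\frac1J-\frac1q}\,\omega_f\big(\pi RN^{\frac1p-\frac12-\frac1J}\big),
\end{equation}
where $\Gamma$ does not depend on $N$ or $R$.

\begin{proof}[Proof of Theorem \ref{ThmMain}\eqref{Main1}]
Let $p=q_X$ and $s=\frac1{(1-\alpha)p}$. There is nothing to prove if $s\geq\frac12$ or $q_Y=\infty$. So assume that $s<\frac12$, which forces $X$ to be infinite dimensional, and that $Y$ has cotype $q$. Take $R=N^{\alpha s+1/J}$, so that $RN^{1/p}=N^{s+1/J}$. Since $\alpha<1$, we have $R\geq(RN^{1/p})^\alpha+1$ for large $N$. As $f$ is expanding at rate $\alpha$, the left-hand side of \eqref{EqKey} tends to infinity with $N$. The right-hand side is $O(N^{\frac12+\frac1J-\frac1q+\theta(s-\frac12)})$. Therefore $\frac1q<\frac1J+\frac{1-\theta}2+\theta s$. Let $J\to\infty$ and $q\to q_Y$.
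\end{proof}

\begin{proof}[Proof of Corollary \ref{CorCompression}]
With $R=N^{\frac12+\frac1J-\frac1p}$, \eqref{EqKey} gives $\beta(\frac12+\frac1J-\frac1p)\leq\frac12+\frac1J-\frac1q$, and we let $J\to\infty$. The reverse inequality follows from Theorem \ref{ThmSnow} if $q>2$, and from Theorem \ref{ThmUniversal} if $q=2$.
\end{proof}

\section{Embeddings into spaces of cotype 2}

The space in Theorem \ref{ThmUniversal} is built from a family of distance functions indexed by probability measures. Each of them is close to a tree metric, and averaging the measures will produce the cotype inequality. Weighting scales by the measure of balls is reminiscent of the measured descent of \cite{KLMN}.

Let $(M,d)$ be a finite metric space whose nonzero distances are at least $1$, and let $B(x,r)$ denote its closed balls. For a probability measure $\nu$ on $M$ and $x\neq z$, put
\[D_\nu(x,z)=1+\int_1^{d(x,z)}\Big(\nu(B(x,r))^{1/2}+\nu(B(z,r))^{1/2}\Big)\frac{dr}r.\]

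\begin{lemma}\label{LemTree}
There is a weighted tree with vertex set $M$ whose path metric $d_T$ satisfies $D_\nu\leq d_T\leq96D_\nu$ on pairs of distinct points.
\end{lemma}

\begin{proof}
Let $\Theta$ be the diameter of $M$ and, for $1\leq r\leq\Theta$, let
\[H(x,r)=\int_r^\Theta\nu(B(x,s))^{1/2}\frac{ds}s.\]
If $d(x,z)\leq r\leq s$, then $B(z,s)\subseteq B(x,2s)$. Hence
\begin{equation}\label{EqH}
|H(x,r)-H(z,r)|\leq\log2\quad\text{whenever }d(x,z)\leq r.
\end{equation}
For $x\neq z$, let $(x|z)=\min\{H(x,d(x,z)),H(z,d(x,z))\}$. As in M. Gromov's approximation of hyperbolic spaces by trees (\cite{Gro}), let $\langle x|z\rangle$ be the maximum of $\min_i(x_i|x_{i+1})$ over all chains $x=x_0,\ldots,x_k=z$ with distinct consecutive terms. Then
\[(x|z)\leq\langle x|z\rangle\leq\min\{H(x,1),H(z,1)\},\]
and $\langle x|z\rangle\geq\min\{\langle x|y\rangle,\langle y|z\rangle\}$ for distinct $x,y,z$. We claim that, with $R=d(x,z)$,
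\begin{equation}\label{EqChain}
\langle x|z\rangle\leq H(x,R)+5.
\end{equation}

Fix a chain from $x$ to $z$ and $t\in(0,R)$. Let $i$ be the first index with $d(x,x_{i+1})>t$, and let $s=d(x_i,x_{i+1})$. Then $t-s<d(x,x_i)\leq t$. So, for $r\geq s$, the ball $B(x_i,r)$ lies in the shell
\[W(t,r)=\{y\in M\mid|d(x,y)-t|\leq2r\}.\]
Using also \eqref{EqH}, we obtain, whether or not $s\leq R$,
\[\min_j(x_j|x_{j+1})\leq H(x_i,s)\leq H(x,R)+\log2+\int_0^R\nu(W(t,r))^{1/2}\frac{dr}r.\]
Now average over $t\in(0,R)$. By Fubini's theorem, the average of $\nu(W(t,r))$ is at most $4r/R$. By Jensen's inequality, the average of the last integral is thus at most $\int_0^R2(r/R)^{1/2}\frac{dr}r=4$. This proves \eqref{EqChain}.

For each $x\in M$ take a segment $[0,H(x,1)+\frac{11}2]$, and glue the segments of $x$ and $z$ along $[0,\langle x|z\rangle]$. The properties of $\langle\cdot|\cdot\rangle$ show that the result is a finite metric tree. The distance between the tips of two segments is
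\[d'(x,z)=11+H(x,1)+H(z,1)-2\langle x|z\rangle.\]
Thus $d'(x,z)-D_\nu(x,z)=10+H(x,R)+H(z,R)-2\langle x|z\rangle$. This is nonnegative by \eqref{EqChain} and symmetry. It is at most $11$ by \eqref{EqH} and the inequality $\langle x|z\rangle\geq(x|z)$. As $D_\nu\geq1$, we get $D_\nu\leq d'\leq12D_\nu$.

Finally, by a theorem of A. Gupta (\cite{Gup}), any subset of a finite weighted tree is the vertex set of a weighted tree whose metric is between $1$ and $8$ times the original one. Apply this to the set of tips.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUniversal}]
Replacing $d(x,z)$ by $\max\{1,d(x,z)\}$ for $x\neq z$, we may assume that nonzero distances are at least $1$. Suppose first that $M$ is finite. Let $K_\nu$ be the set of all $\xi\colon M\to\R$ with $|\xi(x)-\xi(z)|\leq D_\nu(x,z)$ for $x\neq z$. Let $Y$ be $\mathcal M_0(M)$ with the norm
\[\|\mu\|=\sup_\nu\sup_{\xi\in K_\nu}\int\xi\,d\mu,\]
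and let $f(x)=\delta_x-\delta_{x_0}$ for some fixed $x_0\in M$.

Clearly, $\|\delta_x-\delta_z\|\leq1+2\log d(x,z)$. For the lower bound, fix $a\in M$, and let $\xi(a)=-1$ and $\xi(x)=\log d(x,a)$ for $x\neq a$. If $0<d(x,a)\leq d(z,a)$ and $x\neq z$, then $d(z,a)\leq2\max\{d(x,a),d(x,z)\}$, so
\[0\leq\xi(z)-\xi(x)\leq\log2+\log_+\frac{d(x,z)}{d(x,a)}\leq D_{\delta_a}(x,z).\]
Also, $\xi(z)-\xi(a)=1+\log d(a,z)\leq D_{\delta_a}(a,z)$ for $z\neq a$. Hence $\xi\in K_{\delta_a}$ and $\|\delta_z-\delta_a\|\geq1+\log d(a,z)$.

We turn to cotype. Take $\mu_1,\ldots,\mu_n\in Y$, probability measures $\nu_i$, functions $\xi_i\in K_{\nu_i}$, and $a_i\geq0$ with $\sum a_i^2=1$. Put $\nu=\sum a_i^2\nu_i$ and $u=(a_i\xi_i)_i\colon M\to\ell_2^n$. By Minkowski's inequality,
\[\|u(x)-u(z)\|_2\leq D_\nu(x,z)\quad\text{for all }x\neq z.\]
Let $T$ be the tree given by Lemma \ref{LemTree} for $\nu$, rooted at $x_0$. For an edge $e$, let $\ell(e)$ be its length, $e^+$ its endpoint farther from the root, $e^-$ the other one, and $M_e$ the set of vertices which $e$ separates from the root. For all $\mu\in Y$ and $\xi\colon M\to\R$,
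\begin{equation}\label{EqParts}
\int\xi\,d\mu=\sum_e\mu(M_e)\big(\xi(e^+)-\xi(e^-)\big).
\end{equation}
If the increments of $\xi$ are $\ell(e)\,\sign\,\mu(M_e)$, then $\xi$ is $1$-Lipschitz for $d_T$, so $\xi/96\in K_\nu$. Therefore $\sum_e\ell(e)|\mu(M_e)|\leq96\|\mu\|$ for every $\mu$. Since $\|u(e^+)-u(e^-)\|_2\leq\ell(e)$, \eqref{EqParts} and the Cauchy--Schwarz and Khintchine inequalities give
\[\sum_ia_i\int\xi_i\,d\mu_i\leq\sum_e\ell(e)\Big(\sum_i\mu_i(M_e)^2\Big)^{1/2}\leq96\sqrt2\,\E\Big\|\sum_i\eps_i\mu_i\Big\|.\]
Taking the supremum over the $\nu_i$, $\xi_i$ and $a_i$, we get $C_2(Y)\leq96\sqrt2<136$.

For general $M$, let $f_S\colon S\to Y_S$ be the map just constructed for each finite $S\subseteq M$ containing $x_0$, extended by $0$ outside $S$. Take an ultrafilter on these sets which contains $\{S\mid x\in S\}$ for every $x\in M$. The ultraproduct of the $Y_S$ has cotype $2$ with the same constant, and $f(x)=(f_S(x))_S$ is as required.

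For the last statement, let $M$ be a maximal $1$-separated subset of $C[0,1]$. It is countable, so $f(M)$ spans a separable space. Every separable metric space embeds isometrically into $C[0,1]$, and hence coarsely into $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmScale}\eqref{Scale2}]
Suppose \eqref{EqMC} holds for some $m$, and let $h\colon\Z_m^N\to c_0$ be as in \eqref{EqTorus} with $R=m$. If $q>2$, take $g$ from Theorem \ref{ThmSnow} with $p=\infty$ and $\theta=1-2/q$. Applied to $g\circ h$, \eqref{EqMC} gives $N^{1/q}m^\theta\leq2\pi\Gamma m$, that is, $m\geq(2\pi\Gamma)^{-q/2}\sqrt N$. If $q=2$, take $f$ from Theorem \ref{ThmUniversal} with $M=c_0$. Applied to $f\circ h$, \eqref{EqMC} gives $\sqrt N(1+\log m)\leq5\Gamma m$. So $m\geq\sqrt N/(5\Gamma)$, and substituting this into $\log m$ finishes the proof.
\end{proof}

\section{Embeddings of $c_0$}

We finish with Theorem \ref{Thmc0}. Here we cannot afford the loss $N^{1/J}$, but the geometry of $\ell_\infty^N$ lets us smooth in as many new coordinates as we wish. For a map $f$ defined on $RB_X$, let
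\[\rho_f^*(R)=\inf\{\|f(x)-f(z)\|\mid x,z\in RB_X,\ \|x-z\|\geq R\}.\]

\begin{proposition}\label{Propc0}
Suppose $q_X=\infty$, $Y$ has cotype $q$, and $f\colon RB_X\to Y$ is coarse. Then, for all integers $1\leq l\leq k$,
\[\rho_f^*(R)\leq2\omega_f(\pi2^{-l}R)+18\,C_q(Y)\,\omega_f(\pi2^{-k}R)\sum_{i=k-l+1}^k2^{i(1-2/q)}.\]
\end{proposition}

\begin{proof}
Let $C=C_q(Y)$ and $m=2^{k+1}$. For each $N$, let $F_N=f\circ h\colon\Z_m^N\to Y$, with $h$ as in \eqref{EqTorus} for $p=\infty$. Let $\Z^{(\N)}$ be the group of finitely supported integer sequences. For $\mu\in\mathcal M_0(\Z^{(\N)})$, put $\|\mu\|=\limsup_N\|\mu\|_{F_N}$, with the notation of Subsection \ref{SubsecSeminorm}. In this proof, $D(v)=\|\delta_v-\delta_0\|$ and $\Delta=\omega_f(\pi2^{-k}R)$. By \eqref{EqTorus} and subadditivity,
\begin{equation}\label{EqDc0}
D(2^ke_1)\geq\rho_f^*(R),\qquad D(v)\leq\omega_f(\pi2^{-k}R\|v\|_\infty),\qquad D(v)\leq\|v\|_\infty\Delta.
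\end{equation}
The seminorm $\|\cdot\|$ is invariant under translations and finite permutations. It satisfies \eqref{EqMink}, \eqref{EqSmooth} and Lemma \ref{LemSym} when all measures involved are finitely supported on $\Z^{(\N)}$.

Say that a measure \emph{uses} a coordinate if that coordinate is nonzero somewhere on its support. For $t\in\N$, let $|\mu|_t=\inf\|\mu*Q\|$, where $Q$ runs over the finitely supported probability measures on $\{v\in\Z^{(\N)}\mid\|v\|_\infty\leq t\}$ which use no coordinate used by $\mu$. We call such $Q$ \emph{$t$-admissible} for $\mu$. The coordinates used by $Q$ can be moved out of any given finite set without changing $\|\mu*Q\|$. Hence $|\cdot|_t$ is translation invariant. It is also subadditive: if $Q_1$ and $Q_2$ are $t$-admissible for $\mu_1$ and $\mu_2$, and are moved to disjoint sets of new coordinates, then $Q_1*Q_2$ is $t$-admissible for $\mu_1+\mu_2$. So $|\cdot|_t$ is a seminorm, and $|\cdot|_t\leq\|\cdot\|$.

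Let $\beta_t=\sup\{|\delta_u-\delta_0|_t\mid\|u\|_\infty\leq2t\}$, which is finite by \eqref{EqDc0}. We claim that
\begin{equation}\label{EqBeta}
\beta_t\leq9C(2t)^{1-2/q}\Delta.
\end{equation}
Fix $v\in\Z^{(\N)}$ with $\|v\|_\infty\leq t$, let $n=4t^2$, and define
\[V(s)_j=\sign(sv_j)\min\{|v_j|,\lfloor2t|s|\rfloor\}.\]
This map is odd, has finite range, and is bounded by $t$ in the supremum norm. Moreover, $V(s)=\sign(s)v$ for $|s|\geq\frac12$, and $\|V(s)-V(s')\|_\infty\leq2t|s-s'|+1$. Let
\[Z=(V(\gamma_i))_{i\leq n}\quad\text{and}\quad Z'=(V(\gamma_i-n^{-1/2}\bar\gamma))_{i\leq n}.\]
Then $\E(\bar\gamma\delta_{Z'})=0$ by independence, and $\|Z-Z'\|_\infty\leq|\bar\gamma|+1$. So $\|\E(\bar\gamma\delta_Z)\|\leq2\Delta$ by \eqref{EqMink} and \eqref{EqDc0}. Now $\E(\gamma_1\delta_Z)=\sigma*Q$, where $\sigma=\E(\gamma\delta_{V(\gamma)})$ and $Q$ is $t$-admissible for $\sigma$. Lemma \ref{LemSym} therefore gives
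\[|\sigma|_t\leq2C(2t)^{1-2/q}\Delta.\]
As $\E(\gamma\delta_{\sign(\gamma)v})=(2\pi)^{-1/2}(\delta_v-\delta_{-v})$, we also have
\[\big|\sigma-(2\pi)^{-1/2}(\delta_v-\delta_{-v})\big|_t\leq\beta_t\,\E\big(|\gamma|1_{|\gamma|<1/2}\big)\leq(2\pi)^{-1/2}\beta_t/4.\]
Every $u$ with $\|u\|_\infty\leq2t$ is within distance $1$ of $2v$ for some $v$ as above. Hence
\[\beta_t\leq\Delta+2\sqrt{2\pi}\,C(2t)^{1-2/q}\Delta+\beta_t/4,\]
and \eqref{EqBeta} follows.

Let $\mu=\delta_{2^ke_1}-\delta_0$. If $Q$ is $2t$-admissible for $\mu$, then $\mu-\mu*Q$ is an average of measures $\mu*(\delta_0-\delta_u)$ with $\|u\|_\infty\leq2t$. So $|\mu|_t\leq\|\mu*Q\|+2\beta_t$, and therefore $|\mu|_t\leq|\mu|_{2t}+2\beta_t$. Since $|\mu|_{2^{k-1}}\leq\beta_{2^{k-1}}$, we obtain
\[|\mu|_{2^{k-l}}\leq2\sum_{i=k-l}^{k-1}\beta_{2^i}.\]
Finally, \eqref{EqSmooth} and \eqref{EqDc0} give $\rho_f^*(R)\leq2\omega_f(\pi2^{-l}R)+|\mu|_{2^{k-l}}$. Inserting \eqref{EqBeta} completes the proof.
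\end{proof}

\begin{proof}[Proof of Theorem \ref{Thmc0}]
\eqref{c01} We have $\rho_f(R)\leq\rho_f^*(R)$. For $R\geq1$, apply Proposition \ref{Propc0} with $l=k=\lceil\log_2(\pi R)\rceil$. Both values of $\omega_f$ are at most $\omega_f(1)$. The sum is $O(R^{1-2/q})$ if $q>2$, and equals $k$ if $q=2$.

\eqref{c02} Let $f$ be uniformly continuous on $RB_X$; it is coarse because the ball is convex. For $q=2$, the sum in Proposition \ref{Propc0} equals $l$. Letting first $k\to\infty$ and then $l\to\infty$, we get $\rho_f^*(R)=0$. With $R=1$, this shows that $B_X$ does not uniformly embed into $Y$. If $f\colon X\to Y$ is expanding at some rate $\alpha\in[0,1]$, the definition with $L=1/2$ gives $\rho_f^*(R)\to\infty$ as $R\to\infty$. So $f$ cannot be uniformly continuous.
\end{proof}

The exponents in Theorems \ref{ThmMain} and \ref{ThmScale} are optimal, but two endpoint questions remain open.

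\begin{problem}
Let $\alpha,\theta\in(0,1)$ and $p<\infty$. Does Theorem \ref{ThmMain}\eqref{Main2} hold when $\frac1q=\frac{1-\theta}2+\frac\theta{(1-\alpha)p}$?
\end{problem}

\begin{problem}
Let $Y$ have cotype $q$. Is there a single $\Gamma$ with $m_q(Y,N,\Gamma)\leq N^{1/2+o(1)}$? If $q>2$, can one even have $m_q(Y,N,\Gamma)=O(\sqrt N)$ for every such $Y$?
\end{problem}

\end{document}
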